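# Hölder Homeomorphisms and the Van de Ven Conjecture

Claude

*Autonomous unpublished manuscript*

This paper shows that the rationality of a complex surface is preserved by homeomorphisms which need not be differentiable anywhere. Call a homeomorphism $\varphi$ of compact manifolds *$\alpha$-bi-Hölder* if $\varphi$ and $\varphi^{-1}$ are of class $C^{0,\alpha}$. The following three statements hold with one absolute constant $\alpha_0<1$.

**Theorem 1.** *A compact complex surface which admits an $\alpha$-bi-Hölder homeomorphism onto a rational surface, with $\alpha>\alpha_0$, is rational.*

For diffeomorphisms this is due to Friedman and Qin [FQ], and Okonek and Teleman [OT] proved it with Seiberg–Witten invariants. Those invariants also give the smooth invariance of the plurigenera [B], [FM3]. For arbitrary homeomorphisms the Dolgachev surfaces are counterexamples.

The closest work in low regularity is the quasiconformal Yang–Mills theory of Donaldson and Sullivan [DS]. It rests on pulling back a conformal structure, which a Hölder map does not allow. Freedman and Starbird [FrS] raise the problem of bounding the modulus of continuity of homeomorphisms between smooth 4-manifolds.

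We also obtain the Van de Ven conjecture in this generality:

**Corollary 2.** *The Kodaira dimension of compact complex surfaces is invariant under $\alpha$-bi-Hölder homeomorphisms with $\alpha>\alpha_0$.*

Both results depend on a statement about arbitrary 4-manifolds.

**Theorem 3.** *Let $\varphi:X\to Y$ be an orientation-preserving $\alpha$-bi-Hölder homeomorphism, $\alpha>\alpha_0$, of closed connected smooth 4-manifolds with $b^+>0$. Let $w\in H^2(Y,\mathbb Z)$ be odd on some integral homology class. Then $\varphi$ identifies, up to sign, the Donaldson polynomials on $H_2$ belonging to $w$ and $\varphi^*w$, for every charge $\kappa$. If $b^+=1$, this holds in each pair of corresponding chambers.*

The constant $\alpha_0$ given by the proof is very close to 1. I have not determined its best value, and I do not know whether every $\alpha>0$ suffices. The method is to construct a nonlocal perturbation of the instanton equation on $X$ whose solutions converge to instantons on $Y$.

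We first recall the standard construction of the invariants in the form we need ([DK, Ch. 9], [K, §3]). We use $W^{1,8}$ connections $A$ with fixed determinant on $U(2)$-bundles $E$ with $c_1=w$, modulo gauge transformations of determinant one. Put $\mathfrak g=\mathfrak{su}(E)$, let $F$ be the trace-free curvature, and set $c(F)=|F^-|^2-|F^+|^2$. Norms are scaled so that the charge $\kappa=c_2-c_1^2/4$ equals $\int c(F)$.

A *perturbation* is a smooth equivariant map $A\mapsto p(A)\in L^8(\Lambda^+\otimes\mathfrak g)$ with compact derivative, defined for all charges. It is *tame* if:

- $\sup|p(A)|$ is bounded in terms of the energy $\|F\|_2^2$;
- $p(A_n)\to p(A)$ almost everywhere whenever the $A_n$ have bounded energy and converge to $A$ locally uniformly off a finite set.

By Uhlenbeck's theorems [U1], [U2], a sequence with bounded energy and uniformly bounded $F^+$ subconverges in this sense to a $W^{1,8}$ connection. A positive integral charge is lost at each bubble point. For tame $p$, a limit of solutions of $F^+=p(A)$ is again a solution.

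A *holonomy perturbation* is a sum of terms $(\eta(x)\otimes\mathrm{hol}_{\gamma_x}A)_{\mathfrak g}$. Here $\eta$ is a continuous complex self-dual form supported in a ball, and $\gamma_x$ is a smooth family of loops based at $x$, with each $x\mapsto\gamma_x(t)$ a local diffeomorphism. Rapidly convergent sums over a countable dense set of such families form a Banach space of tame perturbations. If $A$ is irreducible, every continuous section of $\Lambda^+\otimes\mathfrak g$ is the value at $A$ of a finite sum. Adding a generic holonomy perturbation therefore makes the irreducible solutions regular. It also makes their restrictions to given immersed surfaces irreducible, since reducibility there has infinite codimension.

Suppose the moduli space has dimension $2d$. Choose surfaces $\Sigma_1,\dots,\Sigma_d$ without triple points. On the space of irreducible $L^8$ connections over $\Sigma_i$, choose a generic section of the line bundle with Chern class $2\mu(\Sigma_i)$. We call its vanishing a *constraint*. For small generic $p$, the signed number of solutions satisfying all constraints is $2^d$ times the Donaldson invariant.

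Losing $l$ units of charge lowers the dimension by $8l$ and removes at most $2l$ constraints. Hence *the count is constant along any path of tame perturbations for which the solutions of charge $\le\kappa$ have bounded energy and are irreducible.*

We use metrics for which no nonzero class $\zeta\equiv w \pmod 2$ with $\zeta^2\ge-4\kappa$ is anti-self-dual. If $b^+=1$, the invariant depends on the chamber of the period point [KoM], and every chamber contains period points [S].

We also need one invariant with $w=0$. It is a version of Donaldson's $\Gamma$-invariant [D1], arranged to avoid the trivial connection in the spirit of the blow-up trick of [MM]. Let $X$ be simply connected with $b^+=1$, and fix a component $\mathcal K$ of the positive cone. Let $\omega$ be a harmonic self-dual form with class in $\mathcal K$. Fix $z\in X$, and let $\vartheta$ be the distance to the cut locus of $z$.

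A *marked connection* is a pair $(A,u)$, where $u\in\mathfrak g_z$ is a unit vector, extended by radial parallel transport. It is *reducible* if $u$ extends to a parallel section. For $w=0$ and $\kappa=1$ consider
$$F^+=\epsilon\vartheta\,\omega\otimes u+\pi_0(A,u).$$
Here $\epsilon>0$ is small and $\pi_0$ is a generic holonomy perturbation, much smaller than $\epsilon$. We now allow terms obtained by transporting $u$ along other families of paths. These perturbations are tame except when a bubble forms at $z$.

A connection of charge $\le0$ with $|F^+|=O(\epsilon)$ has charge zero and is nearly trivial. There is no reducible solution of charge zero, as one sees by pairing with $\omega\otimes u$. The irreducible ones have expected dimension $-4$, so they are absent even in generic one-parameter families. Thus the moduli space $\widehat{\mathcal M}$ is an oriented 4-manifold whose ends consist of connections that are nearly trivial away from $z$.

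Consequently $\mu(\Sigma)$ has a natural compactly supported lift. We represent it by a surface avoiding $z$ and a section which does not vanish near the trivial connection [DK, §5.2]. Put
$$\Gamma(\Sigma)=\langle\mu(\Sigma)\,c_1(u^\perp),\widehat{\mathcal M}\rangle,\qquad \Gamma'(\Sigma,\Sigma')=\langle\mu(\Sigma)\mu(\Sigma'),\widehat{\mathcal M}\rangle .$$
These too are counts of constrained solutions. For $u^\perp$ we use a section depending on the restriction to a small sphere through $z$.

The walls are the hyperplanes $e^\perp$ with $e^2=-1$. When a generic path of metrics crosses one, the parametrized instanton moduli space has a cone point. Its link is $\mathbb{CP}^1$, on which $\mu(\Sigma)$ has degree $e\cdot\Sigma$ [D1]. For small $\epsilon$ the $S^2$-bundle over this link persists in the marked moduli space. Hence $\Gamma'$ is independent of the chamber, and
$$\Gamma(\mathcal C')-\Gamma(\mathcal C)=2\sum_{e^2=-1,\ e\cdot\mathcal C<0<e\cdot\mathcal C'}e. \tag{1}$$
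The orientation convention is the one giving the complex orientation of instanton moduli spaces when $\mathcal K$ contains a Kähler class.

**Proposition 4.** *Let $\varphi$ be as in Theorem 3, with $X$ simply connected and $b^+=1$. In corresponding chambers, $(\Gamma_X,\Gamma'_X)=\pm\varphi^*(\Gamma_Y,\Gamma'_Y)$, with a common sign.*

**Proof** (of Theorem 3 and Proposition 4). Embed $X$ and $Y$ in Euclidean space, with nearest point projections $\mathrm{pr}$. Mollify $\varphi$ and $\varphi^{-1}$ at scale $\delta$ and project. With $\rho=\delta^{\alpha^2}$ and $L=\rho/\delta$, this gives smooth maps $f:X\to Y$ and $h:Y\to X$ of degree one such that
$$\operatorname{dist}(hf,\mathrm{id}),\ \operatorname{dist}(fh,\mathrm{id})\le C\rho,\qquad |\nabla^jf|,\ |\nabla^jh|\le C_jL^j\rho^{1-j}.$$

Constants $C$ never depend on $\rho$. We write $a\prec b$ if $a\le CL^Nb$ with an *absolute* exponent $N$. Only finitely many such exponents occur. Since $L=\rho^{1-1/\alpha^2}$, we can choose $\alpha_0$ so that $L^N\rho^{0.001}\to0$ for all of them. This is the only condition on $\alpha_0$.

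On $X$ we use the determinant connection pulled back by $f$. Its pull-back by $h$ differs from the original by $\prec\rho$, so we suppress trace parts.

For $v$ in the Euclidean unit ball put $T_v(x)=\mathrm{pr}(x+\rho v)$ and $h_v=T_vh$. The symbol $\mathbb E$ denotes averaging against a fixed smooth probability density supported in that ball. Choose functions $\psi_i$ on $Y$, supported in balls $\mathbb B(y_i,\rho)$ of bounded overlap, with
$$\sum\psi_i^2=1,\qquad|\nabla^j\psi_i|\le C_j\rho^{-j},\qquad m_i:=\int\psi_i^2\ge\rho^4/C.$$

Given $A$, trivialize $\mathfrak g$ near $h_v(y_i)$ by radial transport. Extend $\omega\in\Lambda^+_{y_i}\otimes\mathfrak g_{h_v(y_i)}$ radially on $Y$, and define a $\mathfrak g$-valued 2-form on $X$ by
$$J\omega=m_i^{-1/2}f^*(\psi_i\omega).$$
Its support has diameter $\prec\rho$. In this trivialization $|J\omega|+\rho|\nabla J\omega|\prec\rho^{-2}|\omega|$. Because $f$ has degree one, the self-dual and anti-self-dual parts of $J$ satisfy
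$$J_+^*J_+=1+J_-^*J_-.$$

Suppose we are given *data* $\xi_{i,v}\in\Lambda^+_{y_i}\otimes\mathfrak g_{h_v(y_i)}$, measurable in $v$, with $|\xi_{i,v}|\le\Xi$. Define $G=G_{i,v}$ by
$$G^-=(\psi_i\circ f)F^-,\qquad G^+=J_+(J_+^*J_+)^{-1}\big(J_-^*G^-+m_i^{1/2}\xi_{i,v}\big).$$
Then
$$\int_X\langle G\wedge J\omega\rangle=m_i^{1/2}\langle\xi_{i,v},\omega\rangle\quad\text{for all }\omega. \tag{2}$$
With $c_0=(1+2\|J_-\|^2)^{-1}$ we have $(1-c_0)^{-1}J_-^*J_-+\frac12\le J_+^*J_+$. Therefore
$$\|G^+\|_2^2\le(1-c_0)\|G^-\|_2^2+2m_i\Xi^2,\qquad 1/c_0\prec1. \tag{3}$$

Our equation on $X$ is
$$F^+=\sum_i(\psi_i\circ f)\,\mathbb E\,G_{i,v}^+,\qquad\text{equivalently}\qquad F=\sum_i(\psi_i\circ f)\,\mathbb E\,G_{i,v}. \tag{$*$}$$
To imitate an equation $F^+=\pi(B)$ on $Y$, where $\pi$ is a holonomy perturbation, we take
$$\xi_{i,v}=\pi(h_v^*A)(y_i). \tag{4}$$
In the marked case $\pi$ includes the $\epsilon$-term. The marked point on $X$ is then $h(z)$, and $u$ is transported along $t\mapsto h_{tv}(z)$.

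Almost all the paths involved miss any given finite set. By dominated convergence, the right side of $(*)$ with the data (4) is therefore tame, except for bubbles at the marked point. Its derivative is compact, because it depends on $A$ through parallel transport and on $F^-$ through an integral operator with bounded kernel.

Let $A$ solve $(*)$ with any data bounded by $\Xi$. The function $n=\sum\mathbb E|G_{i,v}^+|^2-|F^+|^2$ is non-negative by the Cauchy–Schwarz inequality. Put
$$q_i=\mathbb E\int c(G_{i,v})+3m_i\Xi^2,\qquad \nu=\sum q_i\delta_{y_i}+f_*(n\,d\mathrm{vol}).$$
By (3), $\|G_{i,v}\|_2^2\prec q_i$. Thus $\nu$ is a positive measure on $Y$. Its mass is $\kappa+3\Xi^2\operatorname{vol}Y$, *with no factor of $L$*. For a function $\chi$ on $Y$,
$$\int\chi\,d\nu-\int(\chi\circ f)\,c(F)=3\Xi^2\sum m_i\chi(y_i)+\sum\mathbb E\int(\chi(y_i)-\chi\circ f)\,c(G_{i,v}). \tag{5}$$
The last sum is $\prec\rho\operatorname{Lip}(\chi)$ times the $\nu$-measure of the $\rho$-neighbourhood of $\operatorname{supp}d\chi$.

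**Claim 1:** *If $q=\nu(\mathbb B(f(x),\rho^{0.999}))\le\rho^{0.01}$, then $|F(x)|\prec\rho^{-2}q^{1/2}$.*

Take a ball about $x$ of radius $\prec\rho$ whose inner half contains all the radial paths entering $(*)$ within distance $\rho$ of $x$. On this ball the energy is $\prec q$, hence small, and $|F^+|\prec\rho^{-2}q^{1/2}$. Rescale the ball to unit size and use Coulomb gauge. The interior $W^{1,8}$ estimate bounds the $C^{1/2}$ norm of the connection form by $\prec q^{1/2}$.

The radial transports are then bounded in $C^{1/2}$. So $(*)$ bounds $F^+$ in $C^{1/2}$ near $x$ by $\prec q^{1/2}$, and Schauder's estimate proves the claim. Repeating this bootstrap, without uniform constants, shows that every solution is smooth up to gauge.

We next average $A$ into a connection on $Y$. For $\rho^{0.999}\le s\le\rho^{0.6}$ put $T'_{v'}(y)=\mathrm{pr}(y+sv')$. Transport along $t\mapsto h_{tv}T'_{tv'}(y)$ turns $(h_vT'_{v'})^*A$ into a connection $B_{v,v'}$ on $h^*E$. Set $B=\mathbb E\,B_{v,v'}$. With $N$ a sufficiently large absolute constant, define
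$$M(y)=\sup\{|F(x)|:f(x)\in\mathbb B(y,L^Ns)\},\qquad e(y)=\nu(\mathbb B(y,2L^Ns))^{1/2}.$$

**Claim 2:** *We have*
$$|B-h^*A|\prec sM,\qquad |F_B|\prec s^{-2}e+s^2M^2, \tag{6}$$
$$|F_B^+-\bar\xi|\prec(\rho/s+s)s^{-2}e+Me+s^2M^2. \tag{7}$$
*Here $\bar\xi(y)$ is a combination of the $\xi_{i,v}$ with $y_i\in\mathbb B(y,Cs)$, transported to $y$, with non-negative weights of total $1+O(\rho/s)$. Moreover, with $d\chi$, $M$ and $e$ evaluated at $f(x)$,*
$$\Big|\int_X(\chi\circ f)c(F)-\int_Y\chi\,c(F_B)\Big|\prec\int_X|d\chi|\,sM\,(|F|+s^{-2}e+s^2M^2). \tag{8}$$

The derivative of a transported connection along a homotopy is the contraction of its curvature with the velocity. Hence $|B_{v,v'}-h^*A|\prec sM$. Since curvature is quadratic in the connection, $F_B=\mathbb E F_{B_{v,v'}}$ up to $\prec s^2M^2$.

Fix $y$. Choose a radial gauge $A=d+a$ on a ball $V$ about $h(y)$, of radius $\prec s$, containing all the paths used below. We take $N$ so large that $f(V)\subset\mathbb B(y,L^Ns)$. Then $|a|\prec sM$ on $V$. Up to errors $\prec s^2M^2$, we may therefore replace $F$ by $da$ and ignore parallel transport. This gives
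$$F_B=\mathbb E\,(T'_{v'})^*\beta,\qquad\text{where }\ \beta=h^*\mathsf S\,da,\quad \mathsf S=\mathbb E\,T_v^*.$$

Summing over the blocks which meet $V$, we have
$$\int_V|F|\le\sum\mathbb E\|G_{i,v}\|_1\prec\sum\rho^2q_i^{1/2}\prec s^2e. \tag{9}$$
The function $|\mathsf S\,da|$ is bounded by $C$ times the mean of $|da|$ over balls of radius $C\rho$. The preimage of such a ball under $h$ has volume $\prec\rho^4$. Hence $\int_{\mathbb B(y,Cs)}|\beta|\prec\int_V|da|$. The density $k$ of the random point $T'_{v'}(y)$ is supported in $\mathbb B(y,Cs)$ and satisfies $|\nabla^jk|\le Cs^{-4-j}$. This proves (6).

Extend a unit vector $\omega\in\Lambda_y^+\otimes\mathfrak g_{h(y)}$ radially and put $\theta=k\omega$. The differential of $T'_{v'}$ is parallel transport up to $O(s)$. So, up to $\prec s^{-1}e+s^2M^2$,
$$\langle F_B(y),\omega\rangle=\int_Y\langle\beta\wedge\theta\rangle=\int_X\langle(hf)^*\mathsf S\,da\wedge f^*\theta\rangle.$$

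Apply Cartan's homotopy formula twice: to $da$ along $T_{tv}$, and to $\mathsf S\,da$ along the geodesic homotopy from the identity to $hf$. The first homotopy consists of diffeomorphisms close to the identity. For the second we use the pointwise bound on $\mathsf S\,da$. Near the support of $f^*\theta$ we obtain
$$(hf)^*\mathsf S\,da-da=db,\qquad \int|b|\prec\rho\int_V|da|.$$
By Stokes' theorem we may thus replace $(hf)^*\mathsf S\,da$ by $F$, with error $\prec\rho s^{-3}e+s^2M^2$.

Now insert $(*)$. Pointwise, $f^*(\psi_i\theta)$ differs from $m_i^{1/2}J\theta(y_i)$ by $\prec\rho s^{-5}+s^{-2}M$. By (2) and (9) the integral is
$$\sum m_i\,k(y_i)\,\mathbb E\langle\xi_{i,v},\omega\rangle$$
up to $\prec\rho s^{-3}e+Me$. This proves (7).

Finally, transport along the short geodesics from $x$ to $hf(x)$ gives $|A-f^*B|\prec sM$. Also $\int(\chi\circ f)c(F_{f^*B})=\int\chi\,c(F_B)$, since $f$ has degree one. The Chern–Simons transgression formula, together with (6), gives (8) and proves the claim.

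For now take $s=\rho^{0.999}$, and call $y$ *good* if $e(y)^2\le\rho^{0.01}$. At a good point Claim 1 gives $M\prec\rho^{-2}e$. Hence
$$|F_B^+-\bar\xi|\prec\rho^{0.001}s^{-2}e, \tag{10}$$
and the integrand in (8) is $\prec|d\chi|\rho^{0.995}s^{-4}e^2$. By Fubini's theorem, the integral of $s^{-4}e^2$ over a subset of $Y$, or over its preimage in $X$, is $\prec$ the $\nu$-measure of its $2L^Ns$-neighbourhood.

**Claim 3:** *Put $\Lambda=2^{25}$. There are $\varepsilon_0,r_0>0$ such that the following holds for small $\rho$. Suppose that $\rho^{0.99}\le r\le r_0$, that $\nu(\mathbb B(y,\Lambda r))\le\varepsilon_0$, and that all points at distance between $r$ and $\Lambda r$ from $y$ are good. Then*
$$\nu(\mathbb B(y,r))\le\tfrac12\Lambda^{-3}\nu(\mathbb B(y,\Lambda r))+Cr^4.$$

Write $\mathbb B_t=\mathbb B(y,t)$ and $Q(t)=\int_{\mathbb B_t}c(F_B)$. Let $\mathcal E$ stand for any quantity bounded by $o(1)\nu(\mathbb B_{\Lambda r})+Cr^4$. By (10), the integral of $|F_B^+|^2$ between the radii $r$ and $\Lambda r/2$ is $\mathcal E$. So $Q$ is increasing there up to $\mathcal E$.

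Apply (5) and (8) to radial cut-off functions which decrease on $[r,2r]$ and on $[\Lambda r/4,\Lambda r/2]$. This gives
$$\nu(\mathbb B_r)-\mathcal E\le Q(t)\le\nu(\mathbb B_{\Lambda r})+\mathcal E\qquad(2r\le t\le\Lambda r/4).$$
In particular $|Q|\le2\varepsilon_0$ on this interval if $r_0$ is small.

Modulo integers, $Q(t)$ is the Chern–Simons invariant of $B|_{\partial\mathbb B_t}$, up to sign. The nonzero eigenvalues of $*d$ on the unit 3-sphere have absolute value at least 2. If $t\int_{\partial\mathbb B_t}|F_B|^2$ is below a small constant $\varepsilon_1$, Coulomb gauge on the sphere therefore shows that $Q(t)$ is within $0.51\,t\int_{\partial\mathbb B_t}|F_B^{\rm tan}|^2$ of an integer. That integer is zero. Since $\sqrt2\,|F_B^{\rm tan}|\le|F_B^-|+|F_B^+|$, we get
$$tQ'(t)\ge\tfrac72Q(t)-Ct\int_{\partial\mathbb B_t}|F_B^+|^2.$$
For the remaining $t$ this inequality holds automatically once $7\varepsilon_0\le\varepsilon_1$. Integration yields $Q(2r)\le(8/\Lambda)^{7/2}Q(\Lambda r/4)+\mathcal E$. As $(8/\Lambda)^{7/2}=\Lambda^{-3}/4$, the claim follows.

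**Claim 4:** *Let $\rho\to0$, and let $A=A_\rho$ be solutions of $(*)$ of charge $\kappa$ with data bounded by $\Xi$. After passing to a subsequence and changing gauge, $h^*A$ converges locally uniformly off a finite set $Z$. The limit is a $W^{1,8}$ connection $B_\infty$ with $|F^+|\le\Xi$ and charge at most $\kappa-|Z|$. If the data come by (4) from perturbations converging to $\pi$, then $F^+_{B_\infty}=\pi(B_\infty)$, provided in the marked case that $z\notin Z$.*

We may assume that $\nu$ converges weakly. Let $Z$ be the set of atoms of the limit with mass at least $\varepsilon_0$. Every other point is the centre of a ball $\mathbb B$ with $\nu(\mathbb B)\le\varepsilon_0$ for small $\rho$.

Put $r_j=(3\Lambda)^j\rho^{0.99}$. As long as $r_j\le\rho^{1/2}$, every bad point $y$ with $\mathbb B(y,r_j)\subset\mathbb B$ satisfies
$$\nu(\mathbb B(y,r_j))\ge2^j\rho^{0.01}.$$
This is clear for $j=0$. For the induction step, look at the annulus about $y$ with radii $2r_j$ and $2\Lambda r_j$. If it contains a bad point, then $\mathbb B(y,r_{j+1})$ contains two disjoint balls to which the hypothesis applies. If it does not, Claim 3 applies, and its error $Cr_j^4$ is negligible.

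Since $3\Lambda<2^{27}$, the last $j$ gives a mass of at least $\frac12\rho^{0.01-0.49/27}$, which tends to infinity. So all points of the inner half of $\mathbb B$ are eventually good.

We can now iterate Claim 3. On compact subsets of $Y\setminus Z$ it gives $\nu(\mathbb B(y,r))\le Cr^3$ for $r\ge\rho^{0.99}$. Over these subsets, Claim 1 then gives $|F|\prec\rho^{-0.515}$.

Apply Claim 2 again, this time with $s=\rho^{0.6}$. Then $M\prec\rho^{-0.515}$ and $e\prec\rho^{0.9}$, so
$$|B-h^*A|\prec\rho^{0.085},\qquad|F_B^+-\bar\xi|\prec\rho^{0.1}.$$
If $d\chi$ is supported away from $Z$, the right side of (8) is $\prec\rho^{0.085}$. Together with (5), this shows that
$$\int\chi\,c(F_B)=\int\chi\,d\nu-3\Xi^2\int\chi+o(1). \tag{11}$$

Thus, away from $Z$, the connections $B$ have bounded $F^+$, bounded total energy, and small energy on small balls. By Uhlenbeck's theorems they subconverge there to a connection $B_\infty$ which extends over $Z$. The connections $h^*A$ have the same limit. The charge lost at a point of $Z$ is an integer, because Chern–Simons invariants converge on surrounding spheres. By (11) it equals the mass of the atom, so it is positive.

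For almost every $y$, all the paths used in $\pi(\cdot)(y)$ avoid $Z$. The connections $h_v^*A$ converge off $Z$ uniformly in $v$, and the ambiguity $\prec s^2M$ of short transports tends to zero. Hence $\bar\xi\to\pi(B_\infty)$ almost everywhere. This proves the claim.

From now on let $\pi$ be a small generic perturbation defining the invariants of $Y$.

**Claim 5:** *For small $\rho$, the equation $(*)$ with data (4) computes the invariants of $X$.*

Let $\Omega=(\Omega_1,\dots,\Omega_{b^+})$ be closed forms on $X$ with $\int\Omega_j\wedge\Omega_k=\delta_{jk}$. Trivialize $\mathfrak g$ almost everywhere by transport along shortest geodesics from a point $x$. Repeat the construction of $G$ with the forms $\Omega_k$ in place of the $J\omega$, with $G^-=F^-$, and with $\xi=0$. Averaging $G^+$ over $x\in X$ gives a tame perturbation $p_\Omega$. It is a strict contraction in $F^-$, as in (3), and it vanishes if the $\Omega_k$ are self-dual.

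Let $\omega_k$ be an orthonormal basis of the harmonic self-dual forms on $Y$. We use a path with two parts:

1. Move linearly from the right side of $(*)$ to $p_\Omega$, where $\Omega_k=f^*\omega_k$.
2. Move $\Omega$ to the harmonic self-dual forms of $X$, so that no nonzero $\zeta\equiv w$ with $\zeta^2\ge-4\kappa$ is ever orthogonal to all the $\Omega_k$.

The second part is possible by general position if $b^+>1$. If $b^+=1$, it is possible because we take the period points in corresponding chambers. Along it the energy is bounded. A reducible solution would have its class orthogonal to $\Omega$, so there is none.

Along the first part, (3) and convexity give $\|F\|_2^2\prec\max(\kappa',0)+\Xi^2$ for solutions of charge $\kappa'$. Suppose that at time $t$ there is a solution with $F=F_0\otimes u$, where $u$ is a parallel unit section. Freezing $\omega_k$ at $y_i$ and using (2), we find
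$$\int F_0\wedge\Omega_k=(1-t)\Big(\sum m_i\,\mathbb E\langle\xi_{i,v},\omega_k(y_i)\otimes u\rangle+R\Big),\qquad|R|\prec\rho(\|F\|_2+\Xi). \tag{12}$$
So the class $\zeta$ of the reduction has $|\zeta\cdot\omega_k|\le C\Xi+o(1)$ for all $k$. Only finitely many classes with $\zeta^2\ge-4\kappa$ have bounded self-dual part. For small $\pi$ this forces $\zeta$ to be torsion, contrary to the hypothesis on $w$.

In the marked case, first scale $\pi$ by a factor $\lambda$ decreasing from 1 to a very small $\lambda_0>0$. Then follow the path above, with $\lambda_0\epsilon\vartheta\,\Omega^+\otimes u$ added to $p_\Omega$. Reducible solutions with $\zeta\neq0$ are excluded as before. If $\zeta=0$, the charge is zero, so $\|F\|_2\prec\lambda\epsilon$. The term $R$ in (12) is then negligible against the positive contribution of the $\epsilon$-terms. Hence $\int F_0\wedge\Omega>0$, a contradiction.

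It remains to exclude a bubble at the marked point. During the scaling, its limit would solve $(*)$ with charge $\le0$ and some data of size $O(\epsilon)$. By Claim 4, for small $\rho$ such a solution has charge zero and $h^*A$ is nearly trivial. So there is no other bubble, and the constraint on $\Sigma$ fails. Along the rest of the path the same conclusion holds once $\lambda_0$ is small enough. This proves the claim.

On $X$ we impose the constraints of $Y$, applied to $h^*A$. After a slight change of $h$, these are constraints on the immersed surfaces $h(\Sigma_i)$.

For each $\rho$, we achieve transversality by perturbing the sections and adding a holonomy perturbation on $X$. As these additions tend to zero with $\rho$ fixed, solutions converge to solutions of $(*)$, possibly with bubbles. We can thus take them so small that Claim 4 remains true, the images of these bubbles being included in $Z$.

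A sequence of constrained solutions on $X$, with $\rho\to0$, has $Z=\emptyset$. In the unmarked case this follows from the dimension count on $Y$. In the marked case, a limit with $Z\ne\emptyset$ is nearly trivial and $Z$ is one point. That point lies on $\Sigma$, so it differs from $z$, and the limit would be a solution of charge zero. There is none.

Fix finitely many systems of constraints which determine the invariants in question. Let $B_0,\dots,B_l$ be all the constrained solutions on $Y$. If there are none, there are none on $X$ either.

**Claim 6:** *For small $\rho$ there is an integer $\Delta$ such that, for every $j$, the constrained solutions near $B_j$ count $\Delta$ times the sign of $B_j$.*

Join the $B_j$ by a smooth path $B_t$, $0\le t\le l$, of irreducible connections with continuous $F^+$. Choose a family of perturbations $\pi_\tau$, $\tau=(t,t')\in\mathbb R\times\mathbb R^k$, such that:

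- $\pi_{(j,0)}=\pi$ for all $j$;
- $B_t$ solves the equation for $\tau=(t,0)$;
- the parametrized moduli space is regular along this arc.

This is possible because holonomy perturbations take arbitrary continuous values at an irreducible connection. Let $U$ be a small connected neighbourhood of the arc in the parametrized moduli space.

Restrict $\tau$ to a large compact box, on which all the data are bounded by some $\Xi$. The solutions, together with all connections of lower charge satisfying $|F^+|\le\Xi$, form a space $\mathcal B$ which is compact for convergence off finite sets.

Traces of holonomies, averaged over the families $\gamma_x$, are continuous on $\mathcal B$. They separate gauge classes, and they separate tangent vectors at irreducible connections. Hence $\tau$ and finitely many such traces define a map $\Theta$ to Euclidean space which embeds a neighbourhood of $\overline U$ and sends no other point of $\mathcal B$ into $\Theta(\overline U)$. In the marked case we add finitely many functions $\langle u,\mathrm{hol}\rangle$. The traces already separate $\overline U$ from the lower charges.

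Choose a thin tubular neighbourhood of $\Theta(U)$, with retraction $r$ onto $U$. On $X$ put $\Theta_X(\tau,A)=\mathbb E\,\Theta(\tau,h_v^*A)$. Let $U_\rho$ be the part of the parametrized moduli space on $X$, made regular as above, which $\Theta_X$ sends into this tube.

By Claim 4, for small $\rho$ there is no bubbling or reducibility in the closure of $U_\rho$, and its image lies within $o(1)$ of $\Theta(U)$. So $r\Theta_X:U_\rho\to U$ is a proper map between oriented manifolds of the same dimension. Let $\Delta$ be its degree.

Again by Claim 4, $h^*A$ is uniformly close to $r\Theta_X(\tau,A)$, up to gauge. Near $B_j$, consider the map formed by $\tau-(j,0)$ and the relevant constraint sections. It has a nondegenerate zero at $B_j$. The corresponding map on $U_\rho$ is uniformly close to its composite with $r\Theta_X$. Its local degree is therefore $\Delta$ times the sign of $B_j$, as claimed.

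Claims 5 and 6 show that the invariants of $X$ are an integral multiple of those of $Y$. Interchanging $X$ and $Y$ shows that they agree up to sign. ∎

We turn to simply connected projective surfaces with $p_g=0$, and let $\mathcal K$ contain the Kähler classes. Take a Kähler class in a chamber $\mathcal C$. The moduli space $\mathcal M$ of stable bundles with $c_1=0$ and $c_2=1$ is compact [D1]. Write $[\mathcal M]\in H^2(X)$ for the evaluation of $\mu$ on its virtual class. The proof of the next lemma uses the balancing relation for small instantons found by Donaldson (see [D1]).

**Lemma 5.** *There is an integer $m(X)$ such that*
$$\Gamma(\mathcal C)=2[\mathcal M]+m(X)K_X,$$
*and $\Gamma'$ is $m(X)$ times the intersection form, up to a universal sign. If $X$ is not minimal, then $m(X)=1$.*

**Proof.** Let $\epsilon\to0$ with $\pi_0=o(\epsilon)$. Marked solutions either approach $\mathcal M$ or concentrate at a point $x$ over the trivial connection. The first part is cobordant to an $S^2$-bundle over a perturbation of $\mathcal M$. It contributes $2[\mathcal M]$ to $\Gamma$ and nothing to $\Gamma'$.

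Consider the second part, with $x$ away from $z$, and let $\lambda$ be the scale of the bubble. Below we let first $\epsilon\to0$ and then $R\to\infty$. Between the radii $R\lambda$ and $2R\lambda$, the connection is asymptotic to the tail $a_0$ of the standard instanton, which has size $\lambda^2r^{-3}$. This tail satisfies
$$\int_{\partial\mathbb B}a_0\wedge\omega(x)=c'\lambda^2g(\omega(x)),$$
where $c'\neq0$ is universal and $g:\Lambda_x^+\to\mathfrak g_z$ is the gluing isometry.

Cut off the bubble across this annulus. The resulting connection $d+a$ has small energy, so $\|a\|_4=o(1)$ in a global Coulomb gauge. The elliptic estimate in $W^{1,4/3}\subset L^2$ gives
$$\|a\|_2\le C\|F_{d+a}^+\|_{4/3}\le C(\epsilon+\lambda/R).$$
By Stokes' theorem, $\int F_{d+a}\wedge\omega=o(\epsilon+\lambda^2)$. Evaluating this integral outside and inside the ball of radius $2R\lambda$, we obtain
$$\epsilon\Big(\int\vartheta|\omega|^2\Big)u+c'\lambda^2g(\omega(x))=o(\epsilon+\lambda^2).$$

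The Kähler form has no zeros. So $u^\perp$ is the pull-back of $\omega^\perp\cong K_X^{\pm1}$ under the centre map $x$, with a universal sign. Also $\mu(\Sigma)$ is the pull-back of the dual of $\Sigma$ [DK, §5.3]. The formulas follow, with $\pm m(X)$ the degree of the centre map.

Now let $\sigma:X\to X_1$ contract an exceptional curve $E$. Take a Kähler class close to the pull-back of a generic ample class. The reflection in $E$ is induced by a diffeomorphism, and it moves this chamber across $E^\perp$ only. So (1) gives $\Gamma(\mathcal C)\cdot E=-1$.

For $V\in\mathcal M$, the bundle $V'=(\sigma_*V)^{\vee\vee}$ is semistable. If $V$ were not a pull-back, then
$$1-c_2(V')=\operatorname{length}(V'/\sigma_*V)+\operatorname{length}R^1\sigma_*V>0.$$
Bogomolov's inequality would give $c_2(V')=0$, so $V'$ would be trivial. Then $\sigma_*V$, of colength at most one, would have a section, contradicting stability. Thus every $V$ is trivial on $E$. Hence $[\mathcal M]\cdot E=0$ and $m(X)=1$. ∎

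Put $\Phi_X(x)=\Gamma(\mathcal C)\cdot x$ for $x\in\mathcal C$. By (1) this extends to a continuous convex function on $\mathcal K$. In particular,
$$\Phi_X(x)\ge\Gamma(\mathcal C)\cdot x\quad\text{for all }x\text{ and all }\mathcal C. \tag{13}$$

Suppose that $\varphi:X\to Y$ is as in Proposition 4, that both are surfaces of this kind, and that $Y$ is not minimal. After replacing $X$ by its conjugate if necessary, $\varphi$ matches the cones $\mathcal K$. By (1), $\Gamma_X-\Gamma_Y$ is a constant vector. If it were nonzero, Proposition 4 would give $\Gamma_X=-\Gamma_Y$ in every chamber. Then $\Gamma_Y$ would be constant, contrary to (1). Therefore
$$\Phi_X=\Phi_Y,\qquad m(X)=m(Y)=1. \tag{14}$$

We need two computations of $\Phi$. First, let $Y_n$ be the plane blown up in $n\ge1$ points, with standard basis $H,e_1,\dots,e_n$. For a Kähler class near $H$, the space $\mathcal M$ is empty by Riemann–Roch. So $\Gamma=K$ in that chamber, and $\Phi(H)=-3$.

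Second, let $X$ be a Dolgachev surface blown up in $k\ge0$ points, with primitive fibre class $P$ and exceptional classes $E_i$. Friedman and Morgan [FM1] show that, after a deformation, there is a Kähler class in a chamber $\mathcal C$ with $P\in\overline{\mathcal C}$ for which $[\mathcal M]$ is a non-negative multiple of $P$. If $m(X)=1$, then $\Gamma(\mathcal C)=aP+\sum E_i$ with $a>0$. Averaging (13) over the reflections in the $E_i$, much as in the sign argument of [OT], we get
$$\Phi_X(x)\ge a\,P\cdot x>0\ \text{ on }\mathcal K,\qquad\Phi_X(x)\to0\ \text{ as }x\to P\text{ in }\mathcal C. \tag{15}$$

The next lemma is modelled on the analysis of self-diffeomorphisms of rational surfaces in [FM1].

**Lemma 6.** *Let $n\ge3$, and let $E\in H^2(Y_n,\mathbb Z)$ have square $-1$. If the reflection in $E$ preserves $\Phi$, then a diffeomorphism of $Y_n$ carries $E$ to $e_n$.*

**Proof.** The reflections in $e_n$, $e_i-e_{i+1}$ and $H-e_1-e_2-e_3$ are induced by diffeomorphisms [W]. They generate a Coxeter group $W$. It suffices to show that every isometry $g$ preserving $\mathcal K$ and $\Phi$ lies in $W$, because every reflection in $W$ is conjugate to a generator.

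After composing with an element of $W$, we have $gH=dH-\sum b_ie_i$ with $b_1\ge\dots\ge b_n\ge0$ and $d\ge b_1+b_2+b_3$. By (13), $-3=\Phi(gH)\ge-3d+\sum b_i$. Also $b_i\le d-1$. Noether's estimate now gives
$$d^2-1=\sum b_i^2\le b_1(b_1-b_3)+b_2(b_2-b_3)+3b_3(d-1)\le d(d-1).$$
So $gH=H$, and $g$ is a signed permutation of the $e_i$. Hence $g\in W$. ∎

**Proof** (of Theorem 1). Let $\varphi:X\to Y$ with $Y$ rational. Suppose first that $\varphi$ reverses orientation. Then $b^-(X)=1$, and $b=b^+(X)$ is odd. We have $c_1^2(X)=5b+3$ and $c_2(X)=b+3$. The Miyaoka–Yau inequality forces $b=1$, since $b=3$ would make $X$ a simply connected ball quotient. So $Y$ is an $S^2$-bundle over $S^2$, and it has an orientation-reversing diffeomorphism. We may therefore assume that $\varphi$ preserves orientation.

Then $X$ is simply connected and projective, with $p_g=0$. Suppose it is not rational. Up to deformation, it is a blow-up at distinct points of a minimal surface $X_0$, which is a Dolgachev surface or of general type [BPV]. In the first case $Y$ is diffeomorphic to $Y_n$ with $n\ge9$, and (14) and (15) contradict $\Phi_Y(H)=-3$.

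In the second case we follow the reduction in [FQ], and use two results of that paper.

- There are a rational surface $Y_0$ and an isometry $H^2(Y_0,\mathbb Z)\to H^2(X_0,\mathbb Z)$ which, for some $w\not\equiv0$, some charge and some chamber, does not preserve the Donaldson polynomial up to sign (Corollary 1.6).
- The polynomial of a blow-up restricts, up to sign, to the polynomial of the original surface with the same $w$ and charge, if its chamber has the original chamber in its closure (Lemma 1.3).

Note that $b_2(X_0)\le9$. If $Y=Y_n$ with $n\ge10$, then $X$ has an exceptional class $E$. Its reflection preserves $\Phi_X=\Phi_Y$. By Lemma 6, after composing $\varphi$ with a diffeomorphism, $E=e_n$.

The restriction of $\Phi_{Y_n}$ to $e_n^\perp$ is $\Phi_{Y_{n-1}}$, since the two functions agree near $H$ and have the same jumps (1). So we can repeat this step with the other exceptional classes until $n\le9$.

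For $n\le9$, and for the quadric, every isometry is induced by a diffeomorphism [W]. We may therefore assume that $Y$ is a blow-up of $Y_0$ and that $\varphi^*$ extends the isometry above. The two quoted results now contradict Theorem 3. ∎

**Proof** (of Corollary 2). Suppose first that $\varphi:X\to Y$ preserves orientation. It lifts to finite covers. Let $b$ be the supremum of the first Betti numbers of these covers. The classification of surfaces [BPV] settles the following cases.

- If $b_1$ is odd, the Kodaira dimension is $-\infty,0,1$ according as $b=1,3,\infty$.
- If $b_1$ is even and $\chi(\mathcal O)=0$, it is $-\infty,0,1$ according as $b=2,4,\infty$.
- If $\chi(\mathcal O)<0$, it is $-\infty$.

So let $b_1$ be even, let $\chi(\mathcal O)>0$, and suppose that $\operatorname{kod}X<\operatorname{kod}Y$. By Theorem 1, $X$ is not rational. Hence $X$ deforms to a blow-up of a minimal elliptic surface $X_0$, with primitive fibre class $P$ and exceptional classes $E_1,\dots,E_k$. Likewise write $Y$ as a blow-up of its minimal model $Y_0$, with exceptional classes $E'_1,\dots,E'_{k'}$. Then $K_{Y_0}^2=k'-k$.

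The group $\pi_1(X)$ is a 2-orbifold group, hence residually finite. If it is nontrivial, we pass to a nontrivial finite cover, taking the universal cover when the group is finite. So either $p_g>0$, or $X_0$ is a Dolgachev surface. Three cases remain.

*$X_0$ is a Dolgachev surface.* Then $Y$ is of general type, so $k'>k$, and (14) applies. By (15), an isometry $g$ preserving $\Phi_X$ satisfies $P\cdot gP=0$, and hence fixes $P$. Applying this to the reflections in the $E'_j$ shows that they lie in $P^\perp$. But $P^\perp/\mathbb ZP$ is the sum of the negative $E_8$-lattice and $\langle-1\rangle^k$. It contains at most $k$ orthogonal vectors of square $-1$, a contradiction.

*$p_g>0$ and $Y$ is of general type.* We argue with linear factors, as in [FM2]. The $SU(2)$ polynomials of $Y_0$ are nonzero for large charge [D2], [FM2]. Take $w=\sum E'_j$. The corresponding polynomials of $Y$ are odd in each $E'_j$, and their coefficients of $E'_1\cdots E'_{k'}$ are nonzero multiples of those of $Y_0$ [MM]. By Theorem 3, some nonzero Donaldson polynomial of $X$ is therefore divisible by every $E'_j$.

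The diffeomorphisms of $X_0$ realize a subgroup of finite index in the stabilizer of $P$ in the isometry group of $H^2(X_0,\mathbb Z)/\text{torsion}$ [L]. A further subgroup of finite index fixes each linear factor of our polynomial. It contains the transvections
$$x\mapsto x+(x\cdot P)a-(x\cdot a)P-\tfrac12a^2(x\cdot P)P$$
for all $a$ in a sublattice of finite index of $P^\perp\subset H^2(X_0)$. Their common fixed vectors in $H^2(X)$ are spanned by $P,E_1,\dots,E_k$. The intersection form has rank $k$ on this span, which again contradicts $k'>k$.

*$X_0$ is a K3 surface and $\operatorname{kod}Y=1$.* The Donaldson polynomials of $X$ are polynomials in the intersection form and the $E_i$. By Theorem 3 and the structure theorem [KM], the basic classes of $Y$ lie in the negative definite span of the $E_i$. But they include all the classes $K_{Y_0}+\sum\pm E'_j$ [FS]. So their span contains the nonzero isotropic class $K_{Y_0}$, a contradiction.

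Finally, let $\varphi$ reverse orientation. By Theorem 1 we may assume that neither surface is rational. If one of them, say $Y$, has positive signature $\tau$, then it is of general type and $c_2\ge3\tau$. Hence $c_1^2(X)=2c_2-3\tau>0$, and $X$ is of general type too.

If the signature is zero, both surfaces have $c_1^2=2c_2=8\chi(\mathcal O)$. Both are of general type when this number is positive. Otherwise the three topological criteria at the start of the proof apply. ∎
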